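\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\P{\mathbb P}
\def\E{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tri}{tri}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{The limit law of the random greedy triangle-packing algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Starting from the complete graph on $n$ vertices, the random greedy triangle-packing algorithm deletes the edges of a uniformly random triangle for as long as one exists. The final graph was recently shown to have $(1+o(1))n^{3/2}/(2\sqrt2)$ edges with high probability. We determine the limiting distribution of this number of edges. It is asymptotically normal, with mean $n^{3/2}/(2\sqrt2)-4n/15+O(n^{1/2+o(1)})$ and variance $(1+o(1))\,3n^{3/2}/(10\sqrt2)$.
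\end{abstract}

\section{Introduction}

Let $G(0)$ be the complete graph on $[n]$, and obtain $G(i+1)$ from $G(i)$ by deleting the three edges of a uniformly random triangle of $G(i)$. After some number $M$ of steps no triangle is left. The deleted triangles form a maximal partial Steiner triple system, and the edge set $E(M)$ of $G(M)$ consists of the pairs that it fails to cover. Our subject is the random variable $|E(M)|=\binom n2-3M$.

Bollob\'as and Erd\H{o}s conjectured in 1990 that $|E(M)|$ has order $n^{3/2}$ (see~\cite{bfl15}). Spencer~\cite{spencer} and R\"odl and Thoma~\cite{rt} proved that it is $o(n^2)$ with high probability (w.h.p.). Grable~\cite{grable} obtained $n^{11/6+o(1)}$ and outlined an argument for $n^{7/4+o(1)}$. Bohman, Frieze and Lubetzky~\cite{bfl10} gave a short proof of the bound $O(n^{7/4}\log^{5/4}n)$, and later~\cite{bfl15} showed that $|E(M)|=n^{3/2+o(1)}$ w.h.p. Joos and K\"uhn~\cite{jk} found the exponent for the removal of any strictly $k$-balanced $k$-graph, and conjectured the leading constant.

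The constant was established in two recent preprints, by OpenAI~\cite{openai} and by Keevash~\cite{keevash}. Both show that $|E(M)|/n^{3/2}\to1/(2\sqrt2)$ in $L^2$, and Keevash also treats the general removal process. This locates $|E(M)|$ to within $o(n^{3/2})$. Here we locate it to within its random fluctuations, which have order $n^{3/4}$, and find their law.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that
\[
\E|E(M)|=\frac{n^{3/2}}{2\sqrt2}-\frac{4n}{15}+O\big(n^{1/2}\log^Cn\big),\qquad
\Var|E(M)|=\frac{3n^{3/2}}{10\sqrt2}+O\big(n\log^Cn\big).
\]
Moreover, as $n\to\infty$,
\[
n^{-3/4}\Big(|E(M)|-\frac{n^{3/2}}{2\sqrt2}+\frac{4n}{15}\Big)\longrightarrow N\Big(0,\frac{3}{10\sqrt2}\Big)
\quad\text{in distribution.}
\]
\end{theorem}

The proof expands the solution of the exact differential equations for the probabilities that fixed subgraphs survive. Rate equations of this kind are familiar in random sequential adsorption~\cite{evans}. The main work is to show that our infinite system can be truncated with an arbitrarily small polynomial error, all the way to the end of the process. For this we follow~\cite{openai,keevash} in freezing the graph shortly before the end, and in comparing a backward search in it with a search on a tree. Backward searches go back to Spencer~\cite{spencer}, and the order in which ours proceeds was analysed for greedy independent sets in~\cite{yyi}. Lemma~\ref{lem:tree} and the estimate~\eqref{eq:visit} below are due in substance to~\cite{openai,keevash}; we include proofs in the form we need. We do not address the removal of graphs other than the triangle.

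\section{The evolution of the process}\label{sec:evolution}

It is convenient to work in continuous time. Give each triangle $T$ of $K_n$ an independent priority $\pi_T$, uniform in $[0,1]$. At time $\pi_T$ the triangle \emph{fires}, meaning that its edges are deleted, provided that all three are still present. Let $G_t$ be the graph at time $t$. Each triangle that fires is uniform among those then present, so $G_1$ has the law of $G(M)$. For a set $\cT$ of triangles, $\P^{\cT}$ and $\E^{\cT}$ refer to the process in which the members of $\cT$ are \emph{forbidden} to fire. We identify a graph with its edge set.

The quantities we track are the probabilities $\P^{\cT}(H\subseteq G_t)$. Conditioning on the priority of the first triangle to destroy $H$ gives
\begin{equation}\label{eq:exact}
\frac{d}{dt}\P^{\cT}(H\subseteq G_t)=-\sum_{T\notin\cT,\;T\cap H\ne\emptyset}\P^{\cT\cup\{T\}}(H\cup T\subseteq G_t).
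\end{equation}
A triangle $T\notin\cT$ contained in $H$ can survive only if $\pi_T>t$, so for such a triangle
\begin{equation}\label{eq:mark}
\P^{\cT}(H\subseteq G_t)=(1-t)\,\P^{\cT\cup\{T\}}(H\subseteq G_t).
\end{equation}
If edges survived independently with probability $p$, then~\eqref{eq:exact} would give $dp/dt\approx-np^3$. We therefore set
\[
p=p(t)=(1+2nt)^{-1/2},\qquad s=\log(1/p).
\]
Then $ds=np^2\,dt$ and $0\le s\le\log n$. A prime on a function of time denotes $d/ds$.

A \emph{pattern} $P=(U,H,\cT)$ consists of a set $U\subseteq[n]$, a graph $H$ on $U$, and a set $\cT$ of \emph{marked} triples in $U$ that includes every triangle of $H$. Put
\[
R(P)=p^{-|H|}\,\P^{\cT}(H\subseteq G_t).
\]
For vertex-disjoint patterns $P_1,\dots,P_j$, write $P_B$ for the union of the $P_i$ with $i\in B$, and define the cumulant
\[
\kappa(P_1,\dots,P_j)=\sum_{\Pi}\mu(\Pi)\prod_{B\in\Pi}R(P_B),\qquad \mu(\Pi)=(-1)^{|\Pi|-1}(|\Pi|-1)!\,,
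\]
where $\Pi$ runs over the partitions of $[j]$.

We expect $R(P)\approx1$, and the first correction is as follows. Let $\tri(H)$ and $\ch(H)$ count the triangles and the two-edge paths in $H$. Let $c_{xy}$ be the number of common neighbours $z$ of $x$ and $y$ in $H$ with $xyz\notin\cT$. Define
\[
\Psi(P)=\alpha|H|+\beta\tri(H)+\gamma\ch(H)+\sum_{\{x,y\}\subseteq U}g(c_{xy}),
\]
where $g(0)=0$ and
\[
\alpha=\frac1{15n^2p^3}-\frac2{3np},\quad
\beta=-\frac1{3n^2p^3},\quad
\gamma=\frac2{3np},\quad
g(c)=-c\int_0^tp(z)(1-z)^{c-1}dz .
\]
All of these are $O(n^{-1/2})$, and integration gives
\begin{equation}\label{eq:g}
g(1)=-\frac1{np}+\frac1n,\qquad g(2)-2g(1)=\frac1{3n^2p^3}+O(1/n).
\end{equation}
Patterns are always fixed as $n\to\infty$, and implied constants may depend on them. The notation $O^*$ also hides a power of $\log n$.

\begin{theorem}\label{thm:corr}
Uniformly in $t\in[0,1]$, for any pattern $P$ and any vertex-disjoint patterns $P_i=(U_i,H_i,\cT_i)$,
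\begin{align}
R(P)&=1+\Psi(P)+O^*(n^{-1}),\label{eq:R}\\
\kappa(P_1,P_2)&=\frac{8|H_1||H_2|}{15n^2p}+O^*(n^{-2}),\label{eq:k2}\\
\kappa(P_1,\dots,P_j)&=O^*(n^{1-j}).\label{eq:kj}
\end{align}
\end{theorem}

In particular, the final graph contains a fixed triangle-free graph $H$ with probability $(1+O^*(n^{-1/2}))(2n)^{-|H|/2}$. We close the section by deducing the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $t=1$, so that $p=(2n+1)^{-1/2}$, and write $X=|G_1|=\sum_e\one_e$. By~\eqref{eq:R},
\[
\E\one_e=p(1+\alpha)+O^*(p/n)=p-\frac{8}{15n}+O^*(p/n),
\]
which gives the mean. By~\eqref{eq:R} and~\eqref{eq:g}, two adjacent edges have covariance
\[
p^2(\gamma+g(1))+O^*(n^{-2})=-\frac p{3n}+O^*(n^{-2}).
\]
By~\eqref{eq:k2}, two disjoint edges have covariance $8p/(15n^2)+O^*(n^{-3})$. Hence
\[
\Var X=n^2p\Big(\frac12-\frac13+\frac2{15}\Big)+O^*(n)=\frac{3n^{3/2}}{10\sqrt2}+O^*(n).
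\]

Now let $e_1,\dots,e_m$ be edges, not necessarily distinct, whose union $H$ has components $H_1,\dots,H_j$. We claim that the joint cumulant of $\one_{e_1},\dots,\one_{e_m}$ is $O^*(p^{|H|}n^{1-j})$. The joint cumulant of the $j$ indicators $\one\{H_i\subseteq G_1\}$ satisfies this bound: it vanishes if $H$ contains a triangle, and otherwise~\eqref{eq:kj} applies. By the Leonov--Shiryaev formula~\cite{ls}, it is a sum over those partitions of $[m]$ whose blocks connect all $j$ components, each partition contributing the product of the joint cumulants of its blocks. For a partition with several blocks, let $j_B$ be the number of components of the graph formed by the block $B$. Then $\sum_B(j_B-1)\ge j-1$, so by induction on $m$ the contribution is $O^*(p^{|H|}n^{1-j})$. The only remaining term is the cumulant in the claim.

Since $H$ has at most $|H|+j$ vertices, the $m$-th cumulant of $X$ is $O^*(n^{1+m/2})$. This is $o(n^{3m/4})$ for $m\ge5$. Janson~\cite{janson} proved that if the means and variances of a sequence of random variables converge, and all cumulants of sufficiently high order tend to zero, then the sequence converges to the corresponding normal law. Apply this to $(X-\E X)/n^{3/4}$.
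\end{proof}

\section{Proof of Theorem~\ref{thm:corr}}

The equation for a pattern involves larger patterns, so we need a way to stop. We pass to an alternating sum of the $R(P)$ that is negligible on large patterns and in which the system is triangular. It then suffices to check that the proposed formulas solve the equations approximately.

\subsection{The equations}

For an unmarked triple $T$ that shares an edge with $H$, let $P+T$ be obtained from $P$ by adding the vertices and edges of $T$ and marking all new triangles. Let $c(T)$ be the number of new marks other than $T$. For $e\in H$, write $P_e=P+T$, where $T$ consists of $e$ and a vertex outside $U$. By symmetry, \eqref{eq:exact} and~\eqref{eq:mark} give
\begin{equation}\label{eq:hier}
R'=-\cA R+\cC R,
\end{equation}
where
\begin{align*}
\cA f(P)&=\sum_{e\in H}\big(f(P_e)-f(P)\big),\\
\cC f(P)&=\frac{|U|}n\sum_{e\in H}f(P_e)-\frac1n\sum_{T}p^{1-|T\cap H|}(1-t)^{c(T)}f(P+T).
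\end{align*}
The last sum is over the unmarked triples in $U$ having one or two edges in $H$. All coefficients of $\cC$ are $O(n^{-1/2})$.

We consider functions $f$ of patterns that depend only on the isomorphism type of $(H,\cT)$, so that vertices in no edge and no mark are irrelevant. If $P=(U,F,\cT)$ and $I$ is the set of isolated vertices of $F$, put
\[
\hat f(P)=\sum_{H\subseteq F}\sum_{Z\subseteq I}(-1)^{|F\setminus H|+|Z|}f(U\setminus Z,H,\cT-Z),
\]
where $\cT-Z$ consists of the marks that avoid $Z$. By M\"obius inversion, $f(P)$ is a sum of values of $\hat f$ on patterns with at most $|U|$ vertices.

For $k\ge2$, call a pattern \emph{$k$-tame} if all $c_{xy}\le k$, and its vertices can be ordered so that each one after the first $k$ has at most two earlier neighbours. Every pattern with at most $k$ vertices is $k$-tame. The following is proved in Section~\ref{sec:trunc}.

\begin{proposition}\label{prop:trunc}
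Uniformly in $t\in[0,1]$, every pattern has $R(P)=O(1)$. For all $k$ and $A$ there is $K$ such that every $k$-tame pattern with at least $K$ vertices has $\hat R(P)=O(n^{-A})$.
\end{proposition}

\begin{lemma}\label{lem:stab}
Let $\eta=\eta(n)$. Suppose that, for every pattern, $f=O^*(\eta)$ at time $0$ and $f'=-\cA f+O^*(\eta)$ at all times. Suppose also that for each $k$ we have $\hat f=O^*(\eta)$ on all sufficiently large $k$-tame patterns. Then $f=O^*(\eta)$ on every pattern. The same holds for functions of $j$-tuples of vertex-disjoint patterns, with $\cA$ and the transform applied to their union.
\end{lemma}

\begin{proof}
Write $\tilde f$ for the alternating sum over $H$ alone. Thus $\hat f$ is obtained from $\tilde f$ by taking a difference at each isolated vertex. Let $P=(U,F,\cT)$ be $k$-tame, let $e=uv\in F$, and let $T=uvx$ with $x\notin U$. The contribution of $e$ to $\widetilde{\cA f}(P)$ is
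\[
\sum_{J\subseteq\{uv,ux,vx\}}\tilde f\big(U+x,(F-e)\cup J,\cT+T\big)-\sum_{J\subseteq\{uv\}}\tilde f\big(U,(F-e)\cup J,\cT\big).
\]
Take the differences at the isolated vertices of $F$, and express the result through $\hat f$. Each term becomes a sum over the ways of keeping or deleting those of $u,v,x$ that are now isolated.

The terms in which $x$ is deleted cancel the second sum. The terms in which nothing is deleted have $|U|+1$ vertices. In any other term, $x$ is kept and $u$ or $v$ is deleted, which removes the mark $T$. If $x$ is isolated, it is then irrelevant and the term vanishes. Otherwise, up to symmetry, $J=\{ux\}$ and $v$ is a leaf of $F$. The resulting pattern is isomorphic to $P^v$, which we define to be $P$ with all marks containing $v$ erased. Hence
\[
\hat f(P)'=-\sum_{v\text{ a leaf of }F}\hat f(P^v)-\sum_{Q}\hat f(Q)+O^*(\eta),
\]
where the boundedly many patterns $Q$ have $|U|+1$ vertices. All these patterns are $k$-tame: the new vertex has degree at most two, $T$ is marked, and marks are removed only at isolated vertices.

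Either $P^v$ has fewer marks than $P$, or $P^v=P$, in which case the term damps $\hat f(P)$. Since $s\le\log n$, induction downward on $|U|$ and then upward on $|\cT|$ gives $\hat f=O^*(\eta)$ on all $k$-tame patterns. As $k$ is arbitrary, the result follows. For tuples, colour each vertex by the pattern containing it and give $x$ the colour of $e$. The proof is unchanged.
\end{proof}

\subsection{Solving the equations}

We have $R=1$ at time $0$ and $\cC R=O(n^{-1/2})$. Lemma~\ref{lem:stab} applied to $R-1$ gives $R=1+O^*(n^{-1/2})$. Substituting this in $\cC R$ yields
\[
\cC R(P)=-\frac1{np}\sum_{c_{xy}\ge1}c_{xy}(1-t)^{c_{xy}-1}+O^*(1/n)=\sum_{\{x,y\}}g(c_{xy})'+O^*(1/n).
\]
Next we compute $\cA\Psi$. Attaching a marked triangle $uvx$ to $uv$ adds two edges, one triangle, and $\deg u+\deg v+1$ two-edge paths. It leaves the old $c_{yz}$ unchanged. It gives $c_{xu}=c_{xv}=0$, and $c_{xz}=\one\{uz\in H\}+\one\{vz\in H\}$ for $z\ne u,v$. Summing over $uv\in H$,
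\[
\cA\Psi=(2\alpha+\beta+3\gamma)|H|+3\big(g(2)-2g(1)\big)\tri(H)+2\big(\gamma+g(1)\big)\ch(H).
\]
By~\eqref{eq:g} and $(p^{-a})'=ap^{-a}$,
\[
\alpha'=-2\alpha-\beta-3\gamma,\quad
\beta'=-3\big(g(2)-2g(1)\big)+O(1/n),\quad
\gamma'=-2\big(\gamma+g(1)\big)+O(1/n).
\]
So $f=R-1-\Psi$ satisfies $f'=-\cA f+O^*(1/n)$, and it is $O(1/n)$ at time $0$. On a $k$-tame pattern, $\Psi$ is a sum of terms that each involve at most $2k$ edges and no isolated vertex. Hence $\hat\Psi$ vanishes on large $k$-tame patterns, and Lemma~\ref{lem:stab} proves~\eqref{eq:R}.

We turn to the cumulants. On a disjoint union $P$ of $P_1,\dots,P_j$ we have $\cC=\sum_i\cC_i+\sum_{i\ne l}\mathcal M_{il}$, where $\cC_i$ acts on $P_i$ alone and
\[
\mathcal M_{il}R(P)=\frac1n\sum_{e\in H_i}\sum_{x\in U_l}\Big(R(P_e)-R\big(P+(e\cup\{x\})\big)\Big).
\]
The cumulants are the coefficients of $\log\sum_{B}R(P_B)\prod_{i\in B}z_i$, where $z_i^2=0$. Differentiating this expression shows that $\kappa$ also satisfies~\eqref{eq:hier}, except that in the term $\mathcal M_{il}$ the patterns $P_i$ and $P_l$ are merged into a single argument. Thus
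\begin{equation}\label{eq:keq}
\kappa'=-\cA\kappa+\sum_i\cC_i\kappa+\frac1n\,\Sigma,
\end{equation}
where $\Sigma$ is a bounded signed sum of cumulants of order $j-1$. For $j\ge2$ we have $\kappa=0$ at time $0$. Also $\hat\kappa=\sum_\Pi\mu(\Pi)\prod_B\hat R(P_B)$, and if $P$ is large and tame then so is some $P_B$ in each product. Proposition~\ref{prop:trunc} therefore supplies the last hypothesis of Lemma~\ref{lem:stab}.

Suppose that~\eqref{eq:kj} holds for $j-1$. If all cumulants of order $j$ are $O^*(\eta)$, then Lemma~\ref{lem:stab} improves this to $O^*(\eta n^{-1/2}+n^{1-j})$. Starting from $\eta=1$ and repeating proves~\eqref{eq:kj}.

For $j=2$ we evaluate the last term of~\eqref{eq:keq} by~\eqref{eq:R}. Choosing $x\in U_2$ in place of a new vertex creates $2\deg x$ further two-edge paths, and as many further pairs with $c=1$. The case $x\in U_1$ is symmetric, so
\[
\frac1n\,\Sigma=-\frac8n\big(\gamma+g(1)\big)|H_1||H_2|+O^*(n^{-2})=\frac{8|H_1||H_2|}{3n^2p}+O^*(n^{-2}).
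\]
This is $O^*(n^{-3/2})$. By~\eqref{eq:kj} and Lemma~\ref{lem:stab} we get $\kappa=O^*(n^{-3/2})$, and so $\cC_i\kappa=O^*(n^{-2})$. The function $\omega=8|H_1||H_2|/(15n^2p)$ satisfies $\omega'+\cA\omega=5\omega$, which is the main term above, and $\hat\omega$ vanishes on large patterns. Lemma~\ref{lem:stab} applied to $\kappa-\omega$ proves~\eqref{eq:k2}.\qed

\section{Proof of Proposition~\ref{prop:trunc}}\label{sec:trunc}

We split the process at a time $t_0$ when co-degrees are a small power of $n$. Before $t_0$, martingale estimates show that centred counts of large sparse graphs are tiny. After $t_0$, we show that a product of many centred survival indicators has a tiny mean, unless many of its edges are joined by short sequences of unforbidden triangles. Set
\[
r=120,\quad \epsilon=\frac1{10r},\quad t_0=n^{-\epsilon},\quad \theta=n^{-\epsilon/3},\quad d=np^2,\quad
a_e=\frac{\one\{e\in G_t\}}p,\quad \xi_e=a_e-1 .
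\]
We call a quantity \emph{negligible} if it is $n^{-\omega(1)}$.

\subsection{The process before time $t_0$}

For $t\le t_0$ we have $d\ge n^\epsilon/3$ and $p\ge n^{-\varrho}/2$, where $\varrho=(1-\epsilon)/2$. Each triangle of $G_t$ fires at rate $1/(1-t)$. Let $Y_{uv}$ be the co-degree of $u$ and $v$ in $G_t$. Let $\sigma$ be the first time $t\le t_0$ at which $|Y_{uv}-d|\ge\theta d$ for some pair, with $\sigma=\infty$ if there is none.

Before time $\sigma$, a fixed graph $H\subseteq G_t$ is destroyed at rate at least $|H|(1-\theta)d-O(1)$. Since $\int_0^td=\log(1/p)$,
\begin{equation}\label{eq:dom}
\P(H\subseteq G_t,\ \sigma>t)\le2p^{|H|}\qquad(t\le t_0).
\end{equation}
The same bound holds conditionally on the priorities of boundedly many triangles.

Let $F$ be a fixed graph on a set $V$, with a set $S\subseteq V$ of \emph{roots}. The other vertices are \emph{free}. Given an injective placement of $S$ in $[n]$, let $\psi$ run over its injective extensions to $V$, and put $F^*=F\setminus F[S]$. Write $Z\preceq\lambda$ if, for every fixed $\eta>0$ and outside an event of negligible probability, $|Z|\le n^\eta\lambda$ for all placements and all $t\le\min(\sigma,t_0)$. The number $N$ of extensions with $\psi(F^*)\subseteq G_t$ satisfies
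\begin{equation}\label{eq:ext}
N\preceq\Xi:=\max_{S\subseteq S_1\subseteq V}n^{|V\setminus S_1|}p^{|F|-|F[S_1]|}.
\end{equation}
This is the moment bound of~\cite{jor}. Choose $m$ extensions in turn, and let $S_1$ be the set of vertices mapped to places already used. Then~\eqref{eq:dom} gives $\E[N^m;\sigma>t]=O_m(\Xi^m)$. Markov's inequality applies at the $O(\log n)$ times at which $p$ halves, and $N$ is decreasing in between.

For a set $B$ of free vertices, let $e(B|S)=|F[S\cup B]|-|F[S]|$. Call $(F,S)$ \emph{$\delta$-safe} if $\varrho\,e(B|S)\le(1-\delta)|B|$ for all $B$. If the free vertices can be ordered after the roots so that each has at most two earlier neighbours, then $(F,S)$ is $\epsilon$-safe. For a $\delta$-safe pair with $\delta>0$, a free vertex $v$ and $x\in[n]$, expanding the product and applying~\eqref{eq:ext} gives
\begin{equation}\label{eq:abs}
n^{-|V\setminus S|}\sum_\psi\prod_{e\in F^*}(1+a_{\psi(e)})\preceq1,\qquad
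n^{-|V\setminus S|}\sum_{\psi(v)=x}\prod_{e\in F^*}(1+a_{\psi(e)})\preceq n^{-\delta}.
\end{equation}

We also need to add roots while keeping safety. Let $(F,S)$ be $\delta$-safe, let $\delta_1<\delta$, and let $B_0$ be a set of free vertices. Choose $B\supseteq B_0$ minimizing $(1-\delta_1)|B|-\varrho\,e(B|S)$. The minimum lies between $(\delta-\delta_1)|B|$ and $|B_0|$. Together with minimality, this shows that
\begin{equation}\label{eq:closure}
(F,S\cup B)\text{ is $\delta_1$-safe}\qquad\text{and}\qquad|B|\le|B_0|/(\delta-\delta_1).
\end{equation}
Define the centred count
\[
\Gamma(F,S)=n^{-|V\setminus S|}\sum_\psi\prod_{e\in F^*}\xi_{\psi(e)} .
\]

\begin{lemma}\label{lem:early}
{\rm(a)} For all $j\ge0$ and $\delta\in(\epsilon/2,\epsilon]$ there is $K$ such that $\Gamma(F,S)\preceq n^{-j\epsilon/4}$ whenever $(F,S)$ is $\delta$-safe and has at least $K$ non-isolated free vertices.

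{\rm(b)} If $(F,S)$ is $\epsilon$-safe and $F^*\ne\emptyset$, then $\Gamma(F,S)\preceq n^{-\epsilon/2}$.

{\rm(c)} $\P(\sigma\le t_0)$ is negligible.
\end{lemma}

\begin{proof}
If $F^*\ne\emptyset$ then $\Gamma=0$ at time $0$. Between firings, $\xi_e'=a_e$. A firing of $T$ changes $\Gamma$ by $\sum_I(-1)^{|I|}\Gamma_{I,T}$, where $I$ runs over the nonempty subsets of $F^*$ spanning at most three vertices and
\[
\Gamma_{I,T}=n^{-|V\setminus S|}\sum_{\psi(I)\subseteq T}\ \prod_{e\in I}a_{\psi(e)}\prod_{e\in F^*\setminus I}\xi_{\psi(e)} .
\]
Hence, in time $s$, the drift of $\Gamma$ is
\begin{equation}\label{eq:drift}
-\sum_In^{-|V\setminus S|}\sum_\psi y_{\psi(I)}\prod_{e\in I}a_{\psi(e)}\prod_{e\in F^*\setminus I}\xi_{\psi(e)} .
\end{equation}
Here $y_{\{uv\}}=Y_{uv}/((1-t)d)-1=O(\theta)$. For $|I|\ge2$ we have $y_{\psi(I)}=O(1/d)$, because at most one triangle contains $\psi(I)$.

(a) The case $j=0$ is~\eqref{eq:abs}, with no condition on the number of vertices. Suppose that (a) holds for $j$, and put $\lambda=n^{-j\epsilon/4}$. Fix $\delta_1\in(\epsilon/2,\delta)$. For each $I$, use~\eqref{eq:closure} to find a $\delta_1$-safe root set $S_1\supseteq S\cup V(I)$ with $|S_1\setminus S|\le3/(\delta-\delta_1)$. If $K$ is large enough, then $\Gamma(F,S_1)\preceq\lambda$.

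In the expressions above, sum first over the vertices outside $S_1$, and then apply~\eqref{eq:abs} to $(F[S_1],S)$. The drift is $\preceq\theta\lambda$. Since $I$ contains a free vertex and each edge lies in at most $2d$ triangles,
\[
\Gamma_{I,T}\preceq n^{-\delta}\lambda,\qquad\sum_{T\subseteq G_t}|\Gamma_{I,T}|\preceq d\lambda .
\]
So the martingale part of $\Gamma$ has jumps $\preceq n^{-\delta}\lambda$ and predictable quadratic variation $\preceq n^{-\delta}\lambda^2$. Stop it when these bounds fail. Freedman's inequality~\cite{freedman} bounds the probability of a deviation $x$ by $2\exp(-x^2/(2W+2Jx))$ when the jumps are at most $J$ and the variation is at most $W$. The martingale part is therefore $\preceq n^{-\delta/2}\lambda$. Altogether $\Gamma\preceq n^{-\epsilon/4}\lambda$.

(b) The same argument with $\lambda=1$ shows that the martingale part is $\preceq n^{-\epsilon/2}$. The terms of~\eqref{eq:drift} with $|I|\ge2$ are $\preceq n^{-\epsilon}$. In the other terms, substitute $a_{uv}=1+\xi_{uv}$ and
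\[
y_{\{uv\}}=\frac1n\sum_{x\notin\psi(V)}(\xi_{ux}+\xi_{vx}+\xi_{ux}\xi_{vx})+O(n^{-\epsilon}).
\]
Up to an error $\preceq n^{-\epsilon}$, the drift is $-\sum\Gamma(F_1,S)$. Here $F_1$ is obtained by choosing $uv\in F^*$, joining a new vertex to one or both of $u,v$, and keeping or deleting $uv$. Each $(F_1,S)$ is $\epsilon$-safe. Isolated free vertices may be discarded, with an error $\preceq1/n$. Then $F_1$ either has one more free vertex than $F$, or is isomorphic to $F$, a pendant edge having been replaced. Terms of the second kind damp $\Gamma$. So (b) follows by downward induction on the number of free vertices, starting from (a) with $j=2$.

(c) Up to $O(1/n)$, the quantity $Y_{uv}/d-1$ is a sum of three centred counts rooted at $u,v$. By (b) it is $\preceq n^{-\epsilon/2}$, including at time $\sigma$.
\end{proof}

\subsection{The graph at time $t_0$}

Write $G=G_{t_0}$ and $D=(1-t_0)d(t_0)\sim n^\epsilon/2$. A \emph{walk} of length $l\ge1$ in $G$ is a sequence $e_0,T_1,e_1,\dots,T_l,e_l$, where $e_{i-1}$ and $e_i$ are distinct edges of the triangle $T_i$, and $T_i\ne T_{i+1}$. A \emph{fork} at $e$ is a pair of walks from $e$, each of length at most $r$, with the same last edge and different last triangles. Let $A_u$ be the adjacency matrix of $G[N(u)]$, and let $J_u$ be the projection onto the constant vectors on $N(u)$.

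\begin{lemma}\label{lem:good}
There is a constant $c>0$ such that, outside an event of negligible probability, $G$ has the following properties.
\begin{itemize}
\item[\rm(G1)] Every co-degree is $(1\pm2\theta)D$.
\item[\rm(G2)] $\|A_u/D-J_u\|_2\le n^{-c}$ for every vertex $u$.
\item[\rm(G3)] For all edges $e,f$, there are at most $D^{1/10}$ walks of length at most $r$ from $e$ to $f$, and at most $D^{1/10}$ forks at $e$.
\end{itemize}
\end{lemma}

\begin{proof}
Property (G1) is Lemma~\ref{lem:early}(c). For (G2), let $m=2/\epsilon$ and count the closed paths of length $2m$ in $G[N(u)]$, allowing repeated vertices. A wheel rooted at its centre is $\epsilon$-safe. So Lemma~\ref{lem:early}(b) shows that there are $(1+O(\theta))d^{2m}$ such paths without repetition.

Any other path traces a connected graph on $v<2m$ vertices, with $v\le m+1$ if that graph is a tree. By~\eqref{eq:ext}, the number of these paths is $\preceq\max(d^{2m-1},d^{m+1}/p)=d^{2m-1}$. Hence $\operatorname{tr}(A_u/D)^{2m}=1+O(\theta)$. By (G1), the largest eigenvalue of $A_u/D$ is $1+O(\theta)$, so all others are $O(\theta^{1/2m})$ in absolute value. Since $A_u\one/D=\one+O(\theta)$ entrywise, (G2) follows.

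For (G3), root the graph traced by the walk at the vertices of $e$ and $f$, and the graph traced by the fork at the vertices of $e$. Order the free vertices by first appearance. Each has two earlier neighbours. Each also lies in two different triangles, and so has degree at least three. Any set of $v\ge1$ free vertices therefore meets at least $2v+1$ edges: the $2v$ edges to earlier neighbours, and a third edge at its last vertex. For $v\le2r$ we have
\begin{equation}\label{eq:rigid}
n^vp^{2v+1}\le d^{2r}p\le n^{-1/4}.
\end{equation}
Thus $\Xi=1$ in~\eqref{eq:ext}, which proves (G3).
\end{proof}

Call $G$ \emph{good} if it has these properties. In a good graph, each step of a walk can be chosen in at most $3D$ ways.

\subsection{The process after time $t_0$}

In this subsection we condition on a good graph $G$, and rescale time by $t=t_0+(1-t_0)\tau$. The triangles of $G$ then have independent uniform priorities in $[0,1]$. Put
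\[
q(\tau)=\frac{p(t)}{p(t_0)}=(1+2D\tau)^{-1/2},\qquad\Lambda=\log(1+2D),\qquad
\varpi(l)=D^3\,\frac{(2\Lambda/D)^l}{l!}.
\]
Then $\int_0^1q^2=\Lambda/(2D)$ and
\begin{equation}\label{eq:sum}
\sum_{l\ge0}(3D)^l\varpi(l)=O(D^9).
\end{equation}
An edge is \emph{present at $\tau$} if it has not been deleted before $\tau$.

We now describe the backward search, which ignores forbidden triangles. The \emph{children} of a starting edge are the triangles containing it. A triangle entered through one edge has two \emph{outer} edges, and its children are the other triangles containing one of these. To \emph{test} $T$, reveal the priorities of its children, and then test in increasing order those with priority below $\pi_T$. As soon as one passes, stop and declare that $T$ fails. If none passes, then $T$ passes. The \emph{search from $e$ up to $\tau$} treats the children of $e$ in the same way, with threshold $\tau$. An edge is \emph{reached} if it is an outer edge of a revealed triangle.

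By induction on the priority, a triangle that fails does not fire, and the entry edge of a triangle $T$ that passes is deleted no later than $\pi_T$. This holds whatever the unrevealed priorities are. In particular, $e$ is present at $\tau$ exactly when its search finds no passing child.

The \emph{tree search} is the same procedure, with no forbidden triangles and with a fresh priority drawn at every reveal. Equivalently, it runs on the tree of walks from $e$ with independent priorities. It terminates almost surely, since a given path of length $l$ is decreasing with probability $1/l!$. In this model, let $1-h_{e,T}(\tau)$ be the probability that the child $T$ of $e$ has priority below $\tau$ and would pass. Put $q_e=\prod_{T\ni e}h_{e,T}$. For $T=\{e,f,f_1\}$, independence of the subtrees gives
\[
\frac{d}{d\tau}h_{e,T}=-\frac{q_f\,q_{f_1}}{h_{f,T}\,h_{f_1,T}} .
\]

\begin{lemma}\label{lem:tree}
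Uniformly in $e$, $T$ and $\tau$, we have $q_e=(1+O(D^{-1/4}))q$ and $h_{e,T}=1-O(\Lambda/D)$.
\end{lemma}

\begin{proof}
We follow~\cite[Section~2]{keevash}; see also~\cite{openai}. Let $x_e=\log(q_e/q)$. As long as $\|x\|_\infty\le D^{-1/4}$ and all $h_{e,T}\ge1/2$, integration gives $h_{e,T}=1-O(\Lambda/D)$. Since $ds=Dq^2d\tau$,
\[
x_e'=1-\frac1D\sum_{T=\{e,f,f_1\}}\frac{\exp(x_f+x_{f_1})}{h_{e,T}h_{f,T}h_{f_1,T}}=-(Lx)_e+O(\theta),
\quad\text{where } (Lx)_e=\frac1D\sum_{T=\{e,f,f_1\}}(x_f+x_{f_1}).
\]
As $\theta=O(D^{-1/3})$, it suffices by continuity to show that $\|e^{-zL}\|_\infty\le n^{o(1)}$ for $0\le z\le\log n$.

Let $(\Phi x)_u$ be the average of $x$ over the edges at $u$, and put $(\iota y)_{uv}=y_u+y_v$. By (G2), $\|L-\iota\Phi\|_2=O(n^{-c})$, and by (G1), $\|L-\iota\Phi\|_\infty=O(1)$. By Riesz--Thorin interpolation, $\|L-\iota\Phi\|_m=O(n^{-2c/m})$ for each fixed $m\ge2$.

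Now $\Phi\iota=\mathrm{Id}+Q$, where $Q$ is the simple random walk on $G$. Use the uniform measure on edges and the degree measure on vertices. Then $\Phi$, $\iota/2$ and $Q$ are contractions in $L^m$, and hence so is $e^{-z(\mathrm{Id}+Q)}$. The identity
\[
e^{-z\iota\Phi}=\mathrm{Id}-\int_0^z\iota\,e^{-z_1(\mathrm{Id}+Q)}\Phi\,dz_1
\]
gives $\|e^{-z\iota\Phi}\|_m\le1+2z$. Duhamel's formula and Gronwall's inequality then give $\|e^{-zL}\|_m=O(\log n)$. So $\|e^{-zL}\|_\infty=O(n^{2/m}\log n)$, and $m$ is arbitrary.
\end{proof}

Consider a path $T_1,\dots,T_l$ in the tree. If $T_l$ is revealed, then $T_1,\dots,T_{l-1}$ have decreasing priorities $z_1>\dots>z_{l-1}$. Also, for $2\le i<l$, no child of $T_{i-1}$ with priority below $z_i$ passes. Given the $z_i$, these events concern disjoint subtrees off the path, and each has probability at most $2q(z_i)^2$. Integrating, and using $1\le3Dq(z_1)^2$,
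\begin{equation}\label{eq:visit}
\P(T_l\text{ is revealed})\le2D\,\frac{(\Lambda/D)^{l-1}}{(l-1)!}\le\varpi(l).
\end{equation}
Suppose that two paths share $l_0$ triangles and then continue for $l_1$ and $l_2$ more. Applying the same argument to the three segments shows that both paths are revealed with probability at most $\varpi(l_0)\varpi(l_1)\varpi(l_2)$.

We next transfer an upper bound from the tree to the true process. Given a set $W$ of edges, call $e\in W$ \emph{viable at $\tau$} if it is present at $\tau$ for some choice of priorities, or of forbidden status, for the triangles contained in $W$. Viability depends only on the priorities of the other triangles.

\begin{lemma}\label{lem:viable}
{\rm(a)} If $W_1\subseteq W$ and $|W|\le D^{1/10}$, then for any times $\tau_e$,
\[
\P(\text{every $e\in W_1$ is viable at $\tau_e$})\le\prod_{e\in W_1}2q(\tau_e).
\]
{\rm(b)} If boundedly many triangles are forbidden, then each edge of $G$ is present at $\tau$ with probability $(1+O(D^{-1/4}))q(\tau)$.
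\end{lemma}

\begin{proof}
Call a child of $e\in W$ \emph{clean} if it begins neither a walk of length at most $r$ from $e$ to $W$, nor either walk of a fork at $e$. By (G3), all but $O(D^{1/5})$ children of $e$ are clean. Let $N_e$ be the set of last edges of the walks from $e$ that have length at most $r/4$ and begin with a clean child.

A walk from $e$ of length at most $3r/4$ that begins with a clean child cannot end in $W$, or in $N_f$ for $f\ne e$. In the latter case, joining the two walks and cancelling their common end would give a walk of length at most $r$ between $e$ and $f$ that begins with a clean child of one of them.

Search from the edges $e\in W_1$ in turn, up to $\tau_e$, using only the clean children of $e$. Reveal triangles one at a time. \emph{Abort} the current search if it has reached $D^{10}$ edges, or if it is about to reach an edge that
\begin{itemize}
\item[(i)] lies in $W$ or in some $N_f$ with $f\ne e$,
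\item[(ii)] was reached by an earlier search, or
\item[(iii)] was already reached by this search.
\end{itemize}
Until it aborts, the search reveals only new triangles, none of them contained in $W$. Given the earlier searches, it can therefore be coupled with the tree search.

We bound the conditional probability of aborting. By~\eqref{eq:sum} and~\eqref{eq:visit}, the size limit is hit with probability $O(1/D)$. Let $r_1\le r$. Applying (G3) to the last $r_1$ steps of a walk shows that a given edge is reached at depth at least $r_1$ with probability $O(D^{9.1-r_1})$.

There are $O(D^{r/4+0.1})$ edges of type (i), and they can be reached only at depth greater than $3r/4$. There are $O(D^{10.1})$ edges of type (ii). They lie outside $N_e$, by rule (i) for the earlier searches, so they can be reached only at depth greater than $r/4$. Both cases contribute $O(1/D)$.

At the first repetition (iii), two walks have the same last edge and different last triangles. By cleanliness, one of them has length greater than $r$. Define $l_0,l_1,l_2$ as above. If $l_1$ or $l_2$ is at least $r/2$, apply the first part of (G3) to the last $r/2$ steps of that branch. Otherwise $l_0>r/2$, and the parts of the walks beginning $r/2$ steps before they separate form a fork. In either case there are $O((3D)^{l_0+l_1+l_2}D^{1-r/2})$ such pairs of walks. By~\eqref{eq:sum}, they contribute $O(D^{28-r/2})$. In total, the search aborts with probability $O(1/D)$.

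If the search finds a passing child without aborting, then $e$ is not viable at $\tau_e$. By Lemma~\ref{lem:tree}, the tree search finds no passing clean child with probability $(1+O(D^{-1/4}))q(\tau_e)$. Since $q\ge(3D)^{-1/2}$, this proves (a).

For (b), let $W$ consist of $e$ and the edges of the forbidden triangles of $G$. The upper bound has just been proved. If the search finds no passing child and does not abort, then $e$ is present unless an unclean child fires. There are $O(D^{1/10})$ unclean children. By (a), with its edges added to $W$, each fires with probability at most $\int_0^18q^3\le8/D$. The resulting error is $O(D^{-9/10})=O(D^{-1/4}q)$.
\end{proof}

Put $\zeta_e=\one\{e\text{ is present at }\tau\}/q(\tau)-1$. Let $F_1\subseteq G$ and the forbidden set $\cT$ have bounded size, and define
\[
Z_{\cT}(F_1)=\E^{\cT}\Big[\prod_{e\in F_1}\zeta_e\ \Big|\ G\Big].
\]
By Lemma~\ref{lem:viable}(a), $Z_\cT(F_1)=O(1)$. Call $e\in F_1$ \emph{close} if some walk of length at most $r$ that uses no forbidden triangle joins it to another edge of $F_1$. Otherwise call it \emph{far}.

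\begin{lemma}\label{lem:joint}
If at most $b$ edges of $F_1$ are close, then $Z_\cT(F_1)=O\big(D^{28b-(|F_1|-b)/4}\big)$.
\end{lemma}

\begin{proof}
Expand the moment in joint cumulants. A singleton contributes $O(D^{-1/4})$, by Lemma~\ref{lem:viable}(b). It suffices to show that a block $B$ of $j\ge2$ edges, $j_0$ of them far, has cumulant $O(D^{28j-29j_0})$.

For a partition $\Pi$ of $B$, run the searches from the edges of $B$ using an independent copy of the priorities for each block of $\Pi$. The cumulant is $\sum_\Pi\mu(\Pi)\E_\Pi\prod_{e\in B}\zeta_e$. Join two edges of $B$ if their searches reveal a common triangle, in whichever copies, and let $\Sigma$ be the partition into components. On the event $\Sigma=\Sigma_0$, searches in different blocks of $\Sigma_0$ read disjoint sets of triangles. Hence $\E_\Pi[\prod\zeta_e;\Sigma=\Sigma_0]$ depends on $\Pi$ only through the common refinement $\Pi\wedge\Sigma_0$. If $\Sigma_0$ has more than one block, then by Weisner's theorem~\cite[Section~3.9]{stanley} the sum of $\mu(\Pi)$ over all $\Pi$ with a given $\Pi\wedge\Sigma_0$ is zero. Therefore the cumulant is
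\begin{equation}\label{eq:conn}
O(D^{j/2})\,\max_\Pi\P_\Pi(\Sigma\text{ has one block}).
\end{equation}

A sequence of nested tests $T_1,T_2,\dots$ has decreasing priorities. Moreover, all three edges of $T_i$ are present at the priority of every later triangle in the sequence. For the outer edges this is because the children tested earlier failed, and for the entry edge it follows by induction. Call such a sequence a \emph{chain}. Two joined edges of $B$ are connected by three pieces: a chain, a single triangle, and a reversed chain. The chains may be empty.

Suppose that $\Sigma$ has one block. Order $B$ so that each edge after the first is joined to an earlier one. Take the first edge $e_1$ to be close if possible. Starting from $e_1$, we build a \emph{witness} by processing the resulting pieces in order. In each piece, take the last triangle that shares an edge with the current witness. From there, repeatedly jump to the last triangle of the piece that shares an edge with the current triangle. Add these triangles as a \emph{segment}, unless they are already in the witness.

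The witness has at most $3j$ segments and contains every edge of $B$. Its triangles are distinct, and all but the first in each segment bring two new edges. Each segment has monotone priorities in one copy.

Fix a possible witness whose segments have length at most $\log^2n$. Let $W$ consist of its edges and those of the forbidden triangles of $G$. Consider a segment of length $l$, with priorities $z_1>\dots>z_l$. For at least $l-2$ indices $i$, two new edges of the $i$-th triangle are viable at $z_{i+1}$. Apply Lemma~\ref{lem:viable}(a) in each copy, and use $1\le4Dq(z)^2$ for the remaining variables. Integrating shows that the witness occurs with probability at most the product of $\varpi(l)$ over its segments. The same bound shows that a segment longer than $\log^2n$ occurs anywhere in $G$ with negligible probability.

It remains to count witnesses. Attach each triangle to one of its edges that was already in the witness. This gives a tree of walks from $e_1$. Given the segment lengths, there are $(\log n)^{O(j)}$ choices for the directions and copies of the segments, their attachment points, and the positions of the edges of $B$. Each triangle can then be chosen in at most $3D$ ways.

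For a far edge $e\ne e_1$, the walk from $e_1$ to $e$ has length greater than $r$. The last $r/2$ steps of these walks are disjoint for different far edges. Given its starting edge, each such stretch can be chosen in at most $D^{1/10}$ ways, by (G3). This saves a factor $D^{r/2-1}=D^{59}$ for each of at least $j_0/2$ edges. By~\eqref{eq:sum}, the quantity in~\eqref{eq:conn} is therefore at most
\[
(\log n)^{O(j)}\,D^{j/2+27j-59j_0/2}=O(D^{28j-29j_0}).\qedhere
\]
\end{proof}

\subsection{Completing the proof}

Let $t^\circ=\min(t,t_0)$, and let $a_e^\circ$ and $\xi^\circ_e$ denote the values at that time. The law of $G_{t^\circ}$ under $\P^\cT$ is obtained from $\P$ by using the density
\begin{equation}\label{eq:density}
\prod_{T\in\cT}(1+\chi_T)\le2,\qquad\text{where }\chi_T=\frac{\one\{\pi_T>t^\circ\}}{1-t^\circ}-1 .
\end{equation}
All variables below are polynomially bounded. So we may discard the events that $\sigma\le t^\circ$ or that $G$ is not good. The bound $R(P)=O(1)$ now follows from~\eqref{eq:dom} and Lemma~\ref{lem:viable}(a).

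Let $P=(U,F,\cT)$ be $k$-tame. Then $\hat R(P)$ is the alternating sum of $\E^{\cT-Z}\prod_{e\in F}\xi_e$ over the sets $Z$ of isolated vertices. Each $(U,F,\cT-Z)$ is also $k$-tame. Since $\xi_e=\xi_e^\circ+a_e^\circ\zeta_e$,
\begin{equation}\label{eq:split}
\E^{\cT}\prod_{e\in F}\xi_e=\sum_{F_1\subseteq F}\E^{\cT}\Big[Z_\cT(F_1)\prod_{e\in F_1}a^\circ_e\prod_{e\in F\setminus F_1}\xi^\circ_e\Big].
\end{equation}
If $t\le t_0$, only the term $F_1=\emptyset$ occurs, with $Z_\cT(\emptyset)=1$. We choose constants $b$, $j_1$, $j_2$ and $K$ in this order, depending only on $k$ and $A$.

\medskip\noindent\emph{Terms with $|F_1|\ge j_1$.}
Let $m=\lceil4A\rceil$ and $b=6rm(k+6rm)$. We claim that, whenever $F_1\subseteq F_2\subseteq F$,
\begin{equation}\label{eq:close}
\P(F_2\subseteq G\text{ and more than $b$ edges of $F_1$ are close})=O\big(p(t_0)^{|F_2|}n^{-A}\big).
\end{equation}
Start from the graph $F_2$ on $U$. Repeatedly add a walk that shows some edge to be close and is not contained in the current graph. Suppose that this stops after fewer than $m$ steps, having added at most $3rm$ edges. Every close edge then lies in an unmarked triangle of the resulting graph. Such a triangle contains an added edge, because the triangles of $F$ are marked. By tameness, an added edge lies in at most $k+6rm$ unmarked triangles. So at most $b$ edges are close.

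On the event in~\eqref{eq:close} we can therefore add $m$ walks. As in the proof of (G3), a walk with $v\ge0$ new vertices brings at least $2v+1$ new edges. Now~\eqref{eq:dom} and~\eqref{eq:rigid} give~\eqref{eq:close}.

Choose $j_1$ so that the bound of Lemma~\ref{lem:joint} is $O(n^{-A})$ for $|F_1|\ge j_1$. We have $|\xi_e^\circ|\le1+a_e^\circ$ and $Z_\cT(F_1)=O(1)$. Hence \eqref{eq:dom}, \eqref{eq:density} and~\eqref{eq:close} show that every term with $|F_1|\ge j_1$ is $O(n^{-A})$.

\medskip\noindent\emph{Terms with $|F_1|<j_1$.}
Write $Z_\cT(F_1)=\sum_{\cT_1\subseteq\cT}\Delta_{\cT_1}$, where
\[
\Delta_{\cT_1}=\sum_{\mathcal S\subseteq\cT_1}(-1)^{|\cT_1\setminus\mathcal S|}Z_{\mathcal S}(F_1).
\]
Expanding~\eqref{eq:density} as well, the term of~\eqref{eq:split} becomes a sum over $\cT_1,\cT_2\subseteq\cT$ of
\begin{equation}\label{eq:term}
\E\Big[\Delta_{\cT_1}\prod_{T\in\cT_2}\chi_T\prod_{e\in F_1}a^\circ_e\prod_{e\in F\setminus F_1}\xi^\circ_e\Big].
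\end{equation}

Couple the processes defining $\Delta_{\cT_1}$ by using the same priorities. The alternating sum vanishes unless every $T\in\cT_1$ fires in at least one of them. In that case each such $T$ lies in $G$ and has its edges viable at $\pi_T$, where $W$ is the union of $\cT_1$. We can greedily select at least $|\cT_1|^{1/3}/3$ of these triangles, each having an edge not in those selected earlier. Since $\int_0^1q=O(D^{-1/2})$, Lemma~\ref{lem:viable}(a) gives
\[
\Delta_{\cT_1}=O\big(D^{j_1/2-|\cT_1|^{1/3}/6}\big).
\]
Also $|\chi_T|\le2t_0+\one\{\pi_T\le t_0\}$. By the conditional form of~\eqref{eq:dom}, up to a negligible error the expression~\eqref{eq:term} is $O(D^{j_1/2-|\cT_1|^{1/3}/6}\,t_0^{|\cT_2|})$. Choose $j_2$ so that this is $O(n^{-A})$ unless $|\cT_1|,|\cT_2|<j_2$.

Consider one of the remaining terms. It cancels in the alternating sum over $Z$ unless $\cT_1\cup\cT_2$ covers every isolated vertex of $F$. So we may assume that $F$ has at most $6j_2$ isolated vertices.

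Let $S$ consist of the first $k$ vertices in the tame ordering, so that $(F,S)$ is $\epsilon$-safe. By~\eqref{eq:closure}, there is a $(3\epsilon/4)$-safe root set $S_1\supseteq S$ containing the vertices of $F_1$, $\cT_1$ and $\cT_2$, whose size is bounded independently of $K$. By symmetry, we may average~\eqref{eq:term} over all injective placements of $U$. The factors that depend only on $S_1$ have product $O(n^{A_1})$, with $A_1$ independent of $K$. Averaging the other factors over $U\setminus S_1$ gives $(1+o(1))\Gamma(F,S_1)$ at time $t^\circ$. If $K$ is large enough, Lemma~\ref{lem:early}(a) bounds this by $n^{-A-A_1}$, outside an event of negligible probability. Thus $\hat R(P)=O(n^{-A})$.\qed

\end{document}
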